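\documentclass[11pt]{amsart}
\usepackage[paper=a4paper,text={147mm,230mm},centering]{geometry}
\usepackage{amsmath,amssymb,mathtools}
\usepackage[bookmarks]{hyperref}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\CP}{\mathbb{C}P}
\newcommand{\tM}{\widetilde{M}}
\newcommand{\tN}{\widetilde{N}}
\newcommand{\tX}{\widetilde{X}}
\newcommand{\tL}{\widetilde{L}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\e}{\mathfrak{e}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\seed}{\mathsf{s}}
\newcommand{\vep}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\Spec}{Spec}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
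\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\newtheorem{propx}[thmx]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\begin{document}

\title[Non-displaceable Lagrangian tori in coadjoint orbits]{Cluster algebras and non-displaceable Lagrangian tori in coadjoint orbits}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Motivated by the theorem of Cho--Kim--Kim--Park that most monotone complete flag manifolds contain infinitely many monotone Lagrangian tori, we study a flag manifold $G/P$ with an arbitrary K\"ahler form. We attach a tower of flag manifolds to the K\"ahler class and show that every toric degeneration of the Cox ring adapted to this tower produces a non-displaceable Lagrangian torus. The Floer theory of nearby tori recovers one polytope for each level of the tower. By mutating a Lusztig degeneration in a cluster algebra of rank two, we prove that every coadjoint orbit of a compact Lie group, other than a product of spheres of pairwise distinct areas, contains infinitely many non-displaceable Lagrangian tori that have the same area and Maslov classes and are pairwise inequivalent under symplectomorphisms. If the form is monotone, then so are the tori.
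\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Background}

A cluster algebra in the sense of Fomin--Zelevinsky \cite{FZ} grows out of one seed by repeated mutation, and it usually has infinitely many seeds. For many projective varieties with a cluster structure, each seed gives a toric degeneration \cite{GHKK, FO}. A toric degeneration in turn gives Lagrangian tori in the general fiber \cite{NNU, HK}. Let us call two Lagrangian submanifolds \emph{equivalent} if a symplectomorphism of the ambient manifold carries one onto the other. One would like to know when infinitely many inequivalent tori arise in this way.

For monotone tori, much is known. After Chekanov's first exotic torus \cite{Che}, infinite families were found by Auroux in $\R^6$ \cite{Aur}, by Vianna in $\CP^2$ and del Pezzo surfaces \cite{Via1, Via2}, and by Chanda--Hirschi--Wang in $\CP^n$ \cite{CHW}. Cho--Kim--Kim--Park \cite[Theorem D]{CKKP1} used cluster algebras to produce infinitely many inequivalent monotone tori in the complete flag manifold $G/B$, outside the types $A_1, A_2, A_3, A_4$, and $B_2$. In \cite{CKKP2} they treated the simply laced $G/P$ whose cluster algebra is of infinite type. Recently Diogo--Tonkonog--Vianna--Wu \cite[Theorem B]{DTVW} obtained infinite families in quadrics, in $(\CP^1)^n$, and in $\mathrm{SL}_3/B$, among other spaces.

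Each of these results on flag manifolds concerns a single ray in the K\"ahler cone. As $\lambda$ runs over the whole cone, the manifolds $(G/P, \omega_\lambda)$ run over all coadjoint orbits of compact Lie groups. Away from the anticanonical ray they contain no monotone Lagrangian at all. Inequivalence alone is then a local phenomenon, since Brendel \cite{Bre} found infinitely many inequivalent tori in every Darboux ball of dimension at least six; see also \cite{BHS} for dimension four. The natural global objects are the \emph{non-displaceable} tori, those meeting all of their images under Hamiltonian diffeomorphisms. Nishinou--Nohara--Ueda \cite{NNU} found one in every orbit of $\mathrm{U}(n)$. For a non-monotone regular orbit of $\mathrm{U}(3)$, it is the only non-displaceable Gelfand--Zeitlin fiber by Pabiniak \cite{Pab}. The continuous families of Cho--Kim--Oh \cite{CKO} live in monotone flag manifolds.

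In this paper, we remove the monotonicity hypothesis from the theorem of Cho--Kim--Kim--Park. Two difficulties appear. Non-displaceability requires some knowledge of \emph{all} disk counts of Maslov index two, and these counts, which distinguish the tori in \cite{CKKP1}, are no longer invariants.

\subsection{Main results}

The first half of the paper gives a criterion. Let $X = G/P$. We consider degenerations of the Cox ring of $X$ to the semigroup algebra of a rational polyhedral cone $C$. Such a degeneration produces a torus $L_C \subset X$, and the disk classes of $L_C$ form the lattice dual to that of $C$. Let $n_\beta$ be the count of holomorphic disks of Maslov index two in the class $\beta$ for the standard complex structure.

\begin{propx}[Proposition~\ref{prop_pos}]\label{propA}
Every $n_\beta$ is non-negative, and $n_\beta > 0$ if $\beta$ is the primitive inward normal to a facet of $C$.
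\end{propx}

Every K\"ahler class can be written as $\lambda = a_1 \kappa_1 + \dots + a_h \kappa_h$ with $a_l > 0$, where $\kappa_l$ is the anticanonical class of the $l^{\mathrm{th}}$ member of a \emph{tower} of flag manifolds $X = X_h \to \dots \to X_1$. The monotone case is $h = 1$. The tower singles out faces $C_1 \subset \dots \subset C_h = C$. We call $C$ \emph{adapted} if each facet normal of $C_l$ is the restriction of a facet normal of $C_{l+1}$. An adapted cone determines lattice polytopes $\Delta^\vee_1, \dots, \Delta^\vee_h$, see Section~\ref{ssec_levels}.

\begin{thmx}[Theorem~\ref{thm_criterion}]\label{thmB}
If $C$ is adapted, then $L_C$ is a non-displaceable Lagrangian torus in $(X, \omega_\lambda)$. The polytopes $\Delta^\vee_1, \dots, \Delta^\vee_h$ are symplectic invariants of the oriented spin Lagrangian $L_C$.
\end{thmx}

The second half constructs infinitely many adapted cones. We do not use the cluster structure on the unipotent cell, which may be of finite type. We instead build a cluster algebra of rank two from two Demazure roots of the central fiber (Definition~\ref{def_pair}).

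\begin{propx}[Proposition~\ref{prop_mutation}]\label{propC}
If some adapted cone has a Demazure pair, then there are adapted cones whose polytopes $\Delta^\vee_1$ have arbitrarily large lattice diameter.
\end{propx}

When $G$ is simple and is not $\mathrm{SL}_2$, a simple root and the highest root give a Demazure pair for a suitable Lusztig cone. This leads to our main theorem.

\begin{thmx}[Theorem~\ref{thm_main}]\label{thmD}
Let $X = G/P$ be a flag manifold of any type with any K\"ahler form. Assume that $X$ is not a product of projective lines of pairwise distinct areas. Then $X$ contains infinitely many pairwise inequivalent non-displaceable Lagrangian tori, all with the same area and Maslov classes. If the form is monotone, then the tori are monotone.
\end{thmx}

For a monotone form, the only flag manifold of positive dimension left out is $\CP^1$. It is a true exception, since all its non-displaceable circles are equivalent. We do not know whether the conclusion holds for a product of two or more projective lines of pairwise distinct areas. Our construction needs a level of the tower whose fiber has complex dimension at least two, and these products have none.

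Several ingredients come from earlier work. From \cite{CKKP1} we take the idea that a large entry of an exchange matrix, together with non-negativity of frozen exponents, forces a long segment in a dual polytope. Our mutations are algebraic analogues of those of Vianna and Auroux. Positive coefficients were used to find critical points in \cite{NNU, JR}. Our invariant combines Chekanov's versal deformations \cite{Che} with a variant of the threshold of Fukaya--Oh--Ohta--Ono \cite{FOOO1}. Disks in flag manifolds were lifted to the basic affine space by Kim \cite{Kim}, and the replacement of a disk count by a complex analytic count is in the spirit of Keel--Yu \cite{KY}. We rely on the general Lagrangian Floer theory of \cite{FOOO, Fuk}; what we use is listed in Section~\ref{ssec_floer}.

\section{Flag manifolds, toric degenerations, and Lagrangian tori}

In this section, we attach a tower to a K\"ahler class and a Lagrangian torus to a toric degeneration.

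\subsection{Towers of flag manifolds}

Let $G$ be a simply connected semisimple complex group, $P$ a standard parabolic subgroup, and $X = G/P$, of complex dimension $n$. Let $I_P$ index the simple roots outside the Levi factor of $P$. Set
\[
\Pi \coloneqq \bigoplus_{i \in I_P} \Z \varpi_i = \mathrm{Pic}(X) = H^2(X; \Z).
\]
We write weights as $\nu = \sum \nu_i \varpi_i$ and let $\Pi^+$ be the set of dominant weights in $\Pi$. The K\"ahler classes are the $\lambda \in \Pi_\R$ with all $\lambda_i > 0$. By Moser's argument, all K\"ahler forms in the class $\lambda$ are symplectomorphic, and we write $\omega_\lambda$ for any of them. The anticanonical class $\kappa$ is the sum of the positive roots outside the Levi factor. Each of its coordinates in $\Pi$ is at least $2$.

\begin{definition}
A \emph{tower} for $\lambda$ consists of parabolic subgroups $P = P_h \subsetneq \dots \subsetneq P_1 \subsetneq G$ and real numbers $a_1, \dots, a_h > 0$ such that
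\[
\lambda = a_1 \kappa_1 + \dots + a_h \kappa_h,
\]
where $\kappa_l \in \Pi_l \coloneqq \mathrm{Pic}(X_l) \subset \Pi$ is the anticanonical class of $X_l \coloneqq G/P_l$. We set $c_l \coloneqq a_l + \dots + a_h$, so that $c_1 > \dots > c_h > 0$.
\end{definition}

A tower always exists. Indeed, let $a_h$ be the largest number such that $\lambda - a_h \kappa$ is dominant. Then $\lambda - a_h\kappa$ is either zero or a K\"ahler class on a smaller flag manifold, and we use induction.

\begin{example}
For $X = \mathrm{SL}_3/B$ and $\lambda_1 > \lambda_2$, the tower is $X \to \CP^2$, with $\kappa_1 = 3 \varpi_1$, $\kappa_2 = 2 \varpi_1 + 2 \varpi_2$, $a_1 = (\lambda_1 - \lambda_2)/3$, and $a_2 = \lambda_2/2$.
\end{example}

\subsection{Toric degenerations of the Cox ring}

The Cox ring
\[
R = \bigoplus_{\nu \in \Pi^+} R_\nu, \qquad R_\nu = H^0(X, \mathcal{L}_\nu),
\]
is generated by the spaces $R_{\varpi_i}$. The torus $H \coloneqq \mathrm{Hom}(\Pi, \C^*)$ acts on $Z \coloneqq \Spec R$. Let $\tX \subset Z$ be the open set where none of the spaces $R_{\varpi_i}$ vanishes identically. Then $\tX = G/[P,P]$ is a $2$-connected principal $H$-bundle over $X$, and $Z \setminus \tX$ has complex codimension at least two.

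We say that a $\Pi^+$-graded algebra $R$ with $R_0=\C$ \emph{degenerates} to $R'$ if there is a flat, finitely generated, graded algebra $\mathcal{R}$ over a smooth pointed affine curve whose fiber at the marked point is $R'$ and whose other fibers are isomorphic to $R$.

\begin{lemma}\label{lem_degen}
\begin{enumerate}
\item Let $R$ be a graded subalgebra of a $\Pi$-graded Laurent polynomial ring, with finite-dimensional graded pieces. If its leading exponents for some monomial order form a finitely generated semigroup $\Gamma$, then $R$ degenerates to $\C[\Gamma]$.
\item If $R$ degenerates to $R'$ and $R'$ degenerates to $R''$, then $R$ degenerates to $R''$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (1) is the Rees construction of \cite{Cal, And}. For (2), homogeneous generators of the second family define a map from its base to the multigraded Hilbert scheme $\mathcal{H}$ of a positively graded polynomial ring \cite{HS}. The quotients isomorphic to $R$ form a constructible set $\mathcal{H}_R \subset \mathcal{H}$. Any quotient isomorphic to $R'$ lies in $\overline{\mathcal{H}_R}$, because its generators lift to generators of the nearby fibers of the first family. Hence the point given by $R''$ lies in $\overline{\mathcal{H}_R}$. Pull back the universal family to a smooth curve through this point whose other points lie in $\mathcal{H}_R$.
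\end{proof}

\begin{definition}
A \emph{toric degeneration with cone $C$} is a degeneration of the Cox ring $R$ to $\C[C \cap \tM]$. Here $\tM$ is a lattice, $C \subset \tM_\R$ is a full-dimensional rational polyhedral cone, and the grading comes from a homomorphism $\deg \colon \tM \to \Pi$.
\end{definition}

The map $\deg$ is onto. Its kernel $M$ has rank $n$ by flatness, and $C \cap M_\R = \{0\}$. Let $d$ be the rank of $\tM$, let $\tN$ and $N$ be the duals of $\tM$ and $M$, and let $C^\vee \subset \tN_\R$ be the dual cone. We write $\chi^m$ for the monomial of $m$. A \emph{facet normal} always means a primitive inward normal vector to a facet.

\subsection{Lagrangian tori from toric degenerations}

Fix a toric degeneration. Let $t$ be a local coordinate at the marked point and let $Z_t$ be the fiber of $\Spec \mathcal{R}$ over $t$. For $t \neq 0$ we identify $Z_t$ with $Z$. For $m \in C \cap \tM$, choose a homogeneous lift $g_m \in \mathcal{R}$ of $\chi^m$. Choose a basis $m_1, \dots, m_d$ of $\tM$ contained in $C$, and put $z_i \coloneqq g_{m_i}$. Then $z = (z_1, \dots, z_d)$ identifies the open orbit of $Z_0$ with $(\C^*)^d$, on which $H$ acts freely. For $m \in \tM$, let $z^m$ be the corresponding Laurent monomial in $z$.

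Let $K \coloneqq \{ e^{-1} \leq |z_i| \leq e \}$, and let $\mathcal{U} \subset (\C^*)^d$ be an $H$-invariant open set that contains $K$ and is relatively compact modulo $H$. By flatness, $(z,t)$ is a local isomorphism along the open orbit of $Z_0$. So for small $t$ there are $H$-equivariant holomorphic maps $\sigma_t \colon \mathcal{U} \to Z_t$, depending holomorphically on $t$, such that
\begin{equation}\label{eq_sigma}
z \circ \sigma_t = \mathrm{id}, \qquad g_m \circ \sigma_t = z^m (1 + O(t)) \quad \text{for each fixed } m.
\end{equation}
We use \eqref{eq_sigma} for only finitely many $m$, and we always take $t \neq 0$ sufficiently small. In particular, $\sigma_t(\mathcal{U}) \subset \tX$, and $\mathcal{U}/H$ becomes an open subset of $X$. Define
\[
\tL \coloneqq \sigma_t(\{ |z_1| = \dots = |z_d| = 1 \}) \subset \tX,
\]
and let $L = L_C \subset X$ be its image. This is an $n$-torus with $H_1(L;\Z) = N$. We give it the orientation and the spin structure defined by a translation invariant framing.

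\begin{lemma}\label{lem_torus}
\begin{enumerate}
\item We have $H_2(X, L) = \pi_2(X, L) = \tN$, and $\partial \beta = \beta|_M$.
\item There is a unique $u \in \tM$ with $\la u, \beta \ra = 1$ for all facet normals $\beta$ of $C$. It is the only interior lattice point of $C$ of degree $\kappa$, and the Maslov class is $\mu = 2 \la u, \cdot \ra$.
\item Fix an interior point $p$ of $C$. For small $t$, there is a K\"ahler form $\omega$ in the class $\deg p$ for which $L$ is Lagrangian and $\omega(\beta) = \la p, \beta \ra$.
\item The class of a non-constant stable holomorphic disk on $L$ lies in $C^\vee \setminus \{0\}$. In particular, its Maslov index is at least two.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The preimage of $L$ in $\tX$ retracts to $\tL$, and $\tX$ is $2$-connected. Hence $\pi_2(X, L) = \pi_2(\tX, \tL) = \pi_1(\tL) = \tN$. Since $L$ lifts to $\tX$, the map $H_2(L) \to H_2(X)$ vanishes, so $\pi_2(X,L) = H_2(X,L)$. By the argument principle, $\la m, \beta \ra$ is the intersection number of $\beta$ with the divisor $\{g_m = 0\}$, which is disjoint from $L$.

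(2) The Maslov class is even, so $\mu = 2 \la u, \cdot \ra$ for some $u \in \tM$. Restricting to spheres gives $\deg u = \kappa$. A disk on $\tL$ has the same Maslov index as its projection to $X$, since the vertical bundle pair is trivial. Let $\beta$ be a facet normal. The disk $\zeta \mapsto \zeta^\beta \coloneqq (\zeta^{\la m_i, \beta \ra})_i$ lies in the smooth chart $\C \times (\C^*)^{d-1}$ of $Z_0$ given by this facet, and its Maslov index is two. It deforms to a smooth disk in the smooth locus of $Z_t$ with boundary on $\tL$, and a perturbation moves this disk into $\tX$. Thus $\la u, \beta \ra = 1$. These equations determine $u$. If $u'$ is an interior lattice point of degree $\kappa$, then $u' - u \in C \cap M = \{0\}$.

(3) An interior point is a positive combination of interior lattice points, so we may assume $p \in \tM$. Choose $k$ such that $C \cap \deg^{-1}(k \deg p)$ is a lattice polytope. Since $kp$ is in its relative interior, there are weights $b_m > 0$ on its lattice points with $\sum b_m = 1$ and $\sum b_m m = kp$. Put
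\[
\Phi \coloneqq \frac{1}{2k} \log \sum b_m |g_m|^2, \qquad \Phi_0 \coloneqq \frac{1}{2k} \log \sum b_m |z^m|^2,
\]
and normalize $d^c$ by $d^c \log |\zeta| = \frac{1}{2 \pi} d \arg \zeta$. These $g_m$ form a basis of $R_{k \deg p}$, so $dd^c \Phi$ descends to a K\"ahler form on $X$ in the class $\deg p$. Likewise $dd^c \Phi_0$ descends to a K\"ahler form on $\mathcal{U}/H$. The difference $\Phi_0 - \Phi$ is $H$-invariant and is $O(t)$ with all derivatives. Let $\eta$ be a fixed cutoff function on $\mathcal{U}/H$ equal to $1$ near $L$. Then $\omega \coloneqq dd^c (\Phi + \eta (\Phi_0 - \Phi))$ is K\"ahler for small $t$. Along $\tL$ we have $d^c \Phi_0 = \frac{1}{2\pi} d \arg z^p$. So $L$ is Lagrangian, and Stokes' theorem gives the area.

(4) Let $m$ run over generators of $C$. A disk component meets $\{ g_m = 0 \}$ non-negatively. So does a sphere component, because $\deg m$ is nef. The class is nonzero since its area is positive.
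\end{proof}

\section{Positivity of counting invariants}

The aim of this section is to control the signs of the disk counts of $L$. Let $\beta$ be a class of Maslov index two. By Lemma~\ref{lem_torus}(4), the moduli space $\mathcal{M}_1(L; \beta)$ of holomorphic disks with one boundary marked point is compact and contains no nodal curve. Let $n_\beta \in \Z$ be the virtual degree of its evaluation map, with the sign conventions of \cite{CO, FOOO}.

\begin{proposition}[Proposition~\ref{propA}]\label{prop_pos}
We have $n_\beta \geq 0$. If $\beta$ is a facet normal of $C$, then $n_\beta > 0$.
\end{proposition}

We shall deform the Lagrangian boundary condition to a complex analytic one. We may assume that $\beta$ is one of the finitely many lattice points of $C^\vee$ with $\la u, \beta \ra = 1$. For a function $f$ on the unit circle, let $f_+$ and $f_-$ be the sums of its positive and negative Fourier modes. We begin with an a priori estimate.

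\begin{lemma}\label{lem_estimate}
Let $\varphi \colon \D \to Z_t$ be continuous and holomorphic in the interior. Suppose that
\begin{equation}\label{eq_bdry}
\varphi(\zeta) = \sigma_t \bigl( \zeta^\beta e^{f(\zeta)} \bigr) \quad \text{for } |\zeta| = 1,
\end{equation}
where $f = (f_1, \dots, f_d)$ is continuous and $|\mathrm{Re}\, f_i| \leq 1$.
\begin{enumerate}
\item The function $g_u \circ \varphi$ has exactly one zero, which is simple, and $\varphi(\D) \subset \tX$.
\item If this zero is the origin, then
\[
(f_i)_- = \sum_{j=1}^{\la m_i, \beta \ra} \log (1 - \alpha_{ij}/\zeta) \quad \text{with} \quad |\alpha_{ij}| \leq A |t|^{1/k},
\]
where the constants $A$ and $k$ do not depend on $\varphi$ or $t$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) By \eqref{eq_sigma}, $g_u \circ \varphi$ has winding number $\la u, \beta \ra = 1$. Suppose that all of $R_{\varpi_i}$ vanishes at $\varphi(\zeta_0)$. As $g_u \in R_\kappa$ and the $\varpi_i$-coordinate of $\kappa$ is at least two, $g_u$ lies in the square of the ideal generated by $R_{\varpi_i}$. Then $\zeta_0$ is a multiple zero of $g_u \circ \varphi$, a contradiction.

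(2) The function $g_u(\varphi(\zeta))/\zeta$ has no zeros, so $|g_u (\varphi(\zeta))| \geq c |\zeta|$ on $\D$ for a uniform constant $c > 0$. Choose $k$ with $ku - m_i \in C$ for all $i$. The element $z_i g_{ku - m_i} - g_u^k$ vanishes on $Z_0$, so it is $O(t)$ on $\sigma_t(K)$. By the maximum principle it is $O(t)$ on $\varphi(\D)$. At a zero $\alpha$ of $z_i \circ \varphi$ we therefore have $c^k |\alpha|^k = O(t)$. Finally, write $z_i \circ \varphi = e^{\psi} \prod_j (\zeta - \alpha_{ij})$ with $\psi$ holomorphic and compare with \eqref{eq_bdry}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop_pos}]
Let $\mathcal{B}$ be the set of holomorphic maps $\varphi \colon \D \to \tX$ of class $W^{2,2}$ satisfying \eqref{eq_bdry} with $|f_i| < 1$. It is a complex Banach manifold, since $\bar\partial$ is surjective on a disk when no boundary condition is imposed. Let $\mathcal{H}_+ \subset W^{3/2,2}(S^1, \C^d)$ be the subspace of positive modes. For $s \in [0,1]$, define
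\[
F_s \colon \mathcal{B} \to \mathcal{H}_+ \oplus \C^d \oplus \C, \qquad F_s(\varphi) \coloneqq \bigl( f_+ + s \overline{f_-}, \ f(1), \ g_u(\varphi(0)) \bigr).
\]

\emph{Step 1: the degree of $F_s$ is defined and does not depend on $s$.}
Trivialize $\varphi^* T\tX$ holomorphically. A tangent vector at $\varphi$ becomes a holomorphic function $v \colon \D \to \C^d$, and the variation of $f$ is $Ev$. Here $E \colon S^1 \to \mathrm{GL}_d(\C)$ expresses the trivialization in the frame $z_i \partial_{z_i}$. Since $\mu(\beta) = 2$, the winding number of $\det E$ is $-1$. Thus the Toeplitz operator $v \mapsto (Ev)_+$ is Fredholm of complex index $d+1$. The Hankel operator $v \mapsto (Ev)_-$ is compact, because $E$ is a norm limit of Laurent polynomials. Hence the differential of $F_s$ is a compact perturbation of a complex linear Fredholm operator of index zero. This orients its determinant line.

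If $F_s(\varphi) = 0$, then $f$ is determined by $f_-$ and $s$. By Lemma~\ref{lem_estimate}(2), these functions $f$ form a precompact set in $C^\infty$ and satisfy $|f_i| \leq 1/2$ for small $t$. Embed $Z_t$ in an affine space. By the maximum principle, any sequence of zeros has a subsequence that converges smoothly to a disk in $Z_t$. The limit lies in $\tX$ by Lemma~\ref{lem_estimate}(1). So the zero set in $[0,1] \times \mathcal{B}$ is compact, and the claim follows.

\emph{Step 2: $\deg F_1 = n_\beta$.}
The first two components of $F_1$ vanish exactly when $\mathrm{Re}\, f = 0$ and $f(1) = 0$. This says that $\varphi$ has boundary on $\tL$ and $\varphi(1) = \tilde{o} \coloneqq \sigma_t(1, \dots, 1)$. Let $o \in L$ be the image of $\tilde{o}$. A holomorphic disk on $L$ with value $o$ at $1$ has a unique holomorphic lift of this kind: take any holomorphic lift and correct it by a map $\D \to H$ solving a Dirichlet problem. By Lemma~\ref{lem_estimate}(1), the condition $g_u(\varphi(0)) = 0$ is a slice for $\mathrm{Aut}(\D, 1)$. By Lemma~\ref{lem_estimate}(2), a lift in this slice belongs to $\mathcal{B}$. Hence $F_1^{-1}(0)$ is the fiber of $\mathcal{M}_1(L; \beta) \to L$ over $o$.

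The linearized problems on $X$ and $\tX$ differ by the invertible problem for a trivial bundle pair with a point constraint. On $\tX$, the map $F_1$ is the reduction of the Cauchy--Riemann problem obtained by solving $\bar\partial \varphi = 0$ before imposing the boundary condition. So $F_1$ is a Fredholm model for the fiber, and only the orientations remain to be compared.

The orientation given by the spin structure and the orientation of Step 1 are both defined for every loop $E$ whose determinant has winding number $-1$, and both vary continuously with $E$. These loops form a connected space. The trivial bundle pair and the point constraint contribute fixed signs. So does the slice, because $\mathrm{Aut}(\D,1)$ moves $g_u(\varphi(0))$ by a nonzero complex multiple of the displacement of the origin. Therefore $n_\beta = \pm \deg F_1$, with a sign depending only on $n$ and $d$. For the trivial degeneration of an $n$-dimensional product of $d - n$ projective spaces and a facet normal $\beta$, we have $n_\beta = 1$ by \cite{CO} and $\deg F_0 = 1$ by the computation in Step 3. So the sign is positive.

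\emph{Step 3: the degree of $F_0$.}
The map $F_0$ is holomorphic. Its zero set is a compact analytic space whose points are separated by the holomorphic functions $\varphi \mapsto g_m(\varphi(\zeta))$, so it is finite. An isolated zero of a holomorphic Fredholm map of index zero has positive local degree. Hence $n_\beta \geq \# F_0^{-1}(0) \geq 0$.

Let $\beta$ be a facet normal and consider the same problem in the smooth locus of $Z_0$. The disks near $\zeta^\beta$ are $(\zeta - \alpha)^\beta e^{\psi}$, with $\alpha \in \C$ and $\psi \colon \D \to \C^d$ holomorphic and small. For these,
\[
F_0 = \bigl( \psi_+, \ \beta \log(1 - \alpha) + \psi(1), \ -\alpha e^{\la u, \psi(0) \ra} \bigr),
\]
which has a nondegenerate zero at $(\alpha, \psi) = 0$. The family $Z_t$ is smooth along $\zeta^\beta$, so this zero persists for small $t$ by the implicit function theorem. It lies in $\tX$ by Lemma~\ref{lem_estimate}(1). Thus $n_\beta > 0$.
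\end{proof}

\section{Non-displaceable tori and their polytopes}

The goal of this section is to prove Theorem~\ref{thmB}. We fix a K\"ahler class $\lambda$, a tower for $\lambda$, and a toric degeneration with cone $C$.

\subsection{Adapted cones}\label{ssec_levels}

Consider the faces $C_l \coloneqq C \cap \deg^{-1}(\Pi_{l,\R})$ of $C$. Let $\tM_l$ be the set of lattice points in the span of $C_l$, and put $M_l \coloneqq M \cap \tM_l$ and $\tM_0 = M_0 \coloneqq 0$. The part of $\mathcal{R}$ with degrees in $\Pi_l$ is a toric degeneration of the Cox ring of $X_l$ with cone $C_l$. So $M_l$ has rank $\dim_\C X_l$. By Lemma~\ref{lem_torus}(2), there is a point $u_l \in \tM_l$ of degree $\kappa_l$ that pairs to $1$ with every facet normal of $C_l$.

The point $\sum a_l u_l$ is interior to $C$ and has degree $\lambda$. By Lemma~\ref{lem_torus}(3), we may regard $L = L_C$ as a Lagrangian torus in $(X, \omega_\lambda)$ with
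\begin{equation}\label{eq_area}
\omega_\lambda(\beta) = \sum_{l=1}^h a_l \la u_l, \beta \ra, \qquad \mu(\beta) = 2 \la u_h, \beta \ra.
\end{equation}
In particular, $L$ is monotone if $h = 1$. Define the polytope
\[
\Delta^\vee_l = \Delta^\vee_l(C) \coloneqq \bigl\{ \beta|_{M_l} \bigm| \beta \in C_l^\vee, \ \beta|_{\tM_{l-1}} = 0, \ \la u_l, \beta \ra = 1 \bigr\} \subset M_{l,\R}^*.
\]
It is the convex hull of the restrictions of those facet normals of $C_l$ that vanish on $\tM_{l-1}$.

\begin{definition}
The degeneration, or its cone $C$, is \emph{adapted} if for $1 \leq l < h$, every facet normal of $C_l$ is the restriction to $\tM_l$ of a facet normal of $C_{l+1}$.
\end{definition}

\begin{theorem}[Theorem~\ref{thmB}]\label{thm_criterion}
Let $C$ and $C'$ be cones of toric degenerations adapted to the given tower.
\begin{enumerate}
\item The torus $L_C$ is non-displaceable. It meets every transverse Hamiltonian image of itself in at least $2^n$ points.
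\item Suppose that a symplectomorphism of $(X, \omega_\lambda)$ carries $L_C$ onto $L_{C'}$ and respects the orientations and spin structures. Then for each $l$ there is an isomorphism $M_l \cong M'_l$ that identifies $\Delta^\vee_l(C)$ with $\Delta^\vee_l(C')$.
\end{enumerate}
\end{theorem}

For the rest of this section, $C$ is adapted. The \emph{level} of a nonzero class $\beta \in C^\vee \cap \tN$ is the smallest $l$ with $\beta|_{\tM_l} \neq 0$. We call $\beta$ \emph{tight} if moreover $\la u_j, \beta \ra = 1$ for all $j \geq l$. Put $a \coloneqq \min_l a_l$.

\begin{lemma}\label{lem_levels}
\begin{enumerate}
\item A tight class $\beta$ of level $l$ has $\mu(\beta) = 2$, $\omega_\lambda(\beta) = c_l$, and $\beta|_{M_l} \in \Delta^\vee_l$. Every other class of level at most $l$ has area at least $c_l + a$.
\item Each vertex of $\Delta^\vee_l$ is the restriction of a tight class $\beta$ of level $l$ with $n_\beta > 0$.
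\item If $\xi \in M_{l,\R} \setminus M_{l-1,\R}$, then $\min_{v \in \Delta^\vee_l} \la \xi, v \ra < 0$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The point $u_j$ lies in the relative interior of $C_j$. So for a class of level $l$, the integer $\la u_j, \beta \ra$ is zero for $j < l$ and positive for $j \geq l$. Now use \eqref{eq_area}.

(2) A vertex comes from a facet normal of $C_l$ vanishing on $\tM_{l-1}$. Lift it successively to facet normals of $C_{l+1}, \dots, C_h$. The result is tight, and Proposition~\ref{prop_pos} applies.

(3) Otherwise $\xi$ is non-negative on $C_l^\vee \cap \tM_{l-1}^\perp$, so that $\xi = p + p'$ with $p \in C_l$ and $p' \in \tM_{l-1,\R}$. Then $\deg p = - \deg p' \in \Pi_{l-1,\R}$, where $\Pi_0 = 0$. Hence $p \in \tM_{l-1,\R}$ and $\xi \in M_{l-1,\R}$.
\end{proof}

\subsection{Floer theory}\label{ssec_floer}

Let $\Lambda_0$ be the Novikov ring over $\R$ in a variable $T$, with maximal ideal $\Lambda_+$. Let $L$ be any oriented spin Lagrangian $n$-torus in a closed symplectic manifold $(X, \omega)$, and let $J$ be a compatible almost complex structure. By \cite{FOOO, Fuk}, there are operations $\m_{k,\beta}$ of degree $2 - k - \mu(\beta)$ on $H^*(L; \R)$, indexed by $k \geq 0$ and $\beta \in H_2(X,L)$. For each local system $\rho \colon H_1(L;\Z) \to \R_{>0}$, the sums
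\[
\m_k = \sum_\beta \rho(\partial \beta) T^{\omega(\beta)} \m_{k,\beta}
\]
define a $\Z/2$-graded filtered $A_\infty$ structure on $H^*(L; \Lambda_0)$ with strict unit $\one$. A \emph{weak bounding cochain} is an element $b \in H^{\mathrm{odd}}(L; \Lambda_+)$ with $\sum_k \m_k(b, \dots, b) \in \Lambda_+ \one$. It gives a differential $\m_1^b$ and a product $\m_2^b$ satisfying the Leibniz rule. We use the following properties; see \cite[Theorem 1.1 and Sections 12--13]{Fuk} for the first three, and \cite{FOOO, FOOO1, FOOO2} for the last.
\begin{itemize}
\item[(F1)] The operation $\m_{k,\beta}$ vanishes unless $\beta$ is a sum of classes of stable $J$-holomorphic disks. For a flat metric on $L$, the only nonzero operation with $\beta = 0$ is $\m_{2,0}$, the cup product up to sign. If all non-constant stable disks have Maslov index at least two, then $\m_{0,\beta} = n_\beta \one$ for $\mu(\beta) = 2$, and $\m_{0,\beta} = 0$ otherwise.
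\item[(F2)] (Divisor axiom) For $\theta \in H^1(L;\R)$ and $x_i$ of odd degree,
\[
\sum_{i=0}^k \m_{k+1,\beta}(x_1, \dots, x_i, \theta, x_{i+1}, \dots, x_k) = \theta(\partial \beta) \, \m_{k,\beta}(x_1, \dots, x_k).
\]
\item[(F3)] For each $\rho$, the algebra is independent of $J$ and all other choices, up to a unital filtered $A_\infty$ isomorphism.
\item[(F4)] If $\m_1^b = 0$ for some $(\rho, b)$, then $L$ is non-displaceable and meets every transverse Hamiltonian image in at least $2^n$ points.
\end{itemize}
By (F2), for $\theta \in H^1(L; \R)$ we have
\begin{equation}\label{eq_m1}
\m_1^b(\theta) = \sum_\beta \theta(\partial \beta) \, \rho(\partial \beta) \, T^{\omega(\beta)} \sum_{k \geq 0} \m_{k,\beta}(b, \dots, b).
\end{equation}
We define the \emph{threshold} of $L$ by
\[
\e(L) \coloneqq \sup_{(\rho, b)} \ \inf \{ c \geq 0 \mid T^c \one \in \mathrm{Im}\, \m_1^b \},
\]
where $\rho$ runs over positive local systems and $b$ over weak bounding cochains. By (F3), it is invariant under symplectomorphisms respecting orientations and spin structures.

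\begin{lemma}\label{lem_algebra}
Let $b$ be a weak bounding cochain and let $c \geq 0$.
\begin{enumerate}
\item If $\m_1^b$ is divisible by $T^c$ on $H^1(L;\R)$, then it is divisible by $T^c$ everywhere.
\item If $\m_1^b(\theta) = T^c x$ for some $\theta$, where $x$ is congruent to a nonzero real multiple of $\one$ modulo $\Lambda_+$, then $T^c \one \in \mathrm{Im}\, \m_1^b$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Otherwise $\m_1^b = T^{c'} \delta$ with $c' < c$ and $\delta \not\equiv 0$ modulo $\Lambda_+$. The reduction of $\delta$ is, up to signs, a derivation of $H^*(L;\R)$ vanishing on $H^1(L;\R)$. So it is zero, a contradiction.

(2) The element $x$ is a cocycle. The map $\m_2^b(x, \cdot)$ commutes with $\m_1^b$ up to sign, and it is invertible because its reduction is. So $\one = \m_2^b(x, x')$ for a cocycle $x'$, and $T^c \one = \pm \m_1^b \m_2^b(\theta, x')$.
\end{proof}

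\subsection{A positive critical point}

We return to $L = L_C$ with the standard complex structure. For $x \in H^1(L;\Lambda_0) = M \otimes \Lambda_0$, consider the finite sum
\[
W(x) \coloneqq \sum_{\mu(\beta) = 2} n_\beta \, T^{\omega_\lambda(\beta)} e^{\la x, \beta \ra}.
\]
Write $x = \bar{x} + b$ with $\bar{x} \in M_\R$ and $b \in M \otimes \Lambda_+$, and put $\rho = e^{\bar{x}}$. By Lemma~\ref{lem_torus}(4), (F1), and (F2), $b$ is a weak bounding cochain and
\begin{equation}\label{eq_dW}
\m_1^b(\theta) = \partial_\theta W(x) \cdot \one \qquad (\theta \in M_\R).
\end{equation}

\begin{lemma}\label{lem_crit}
The function $W$ has a critical point $x^* \in M \otimes \Lambda_0$.
\end{lemma}

\begin{proof}
On $M_\R$, let $W_l \coloneqq \sum n_\beta e^{\la \cdot, \beta \ra}$, summed over the tight classes of level $l$. It is invariant under translation by $M_{l-1,\R}$. By Proposition~\ref{prop_pos} and Lemma~\ref{lem_levels}(2) and (3), its restriction to any translate of $M_{l,\R}$ is proper with positive definite Hessian modulo $M_{l-1,\R}$.

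Minimize $W_h$ on $M_\R$, then $W_{h-1}$ on the set of minimizers, and so on. We obtain $\bar{x} \in M_\R$ with $\partial_\theta W_l(\bar{x}) = 0$ for all $l$ and all $\theta \in M_l$.

Choose a basis $\theta_1, \dots, \theta_n$ of $M$ compatible with the flag $M_1 \subset \dots \subset M_h$, and let $l(i)$ be the smallest $l$ with $\theta_i \in M_l$. Only classes of level at most $l(i)$ contribute to $\partial_{\theta_i} W$. By Lemma~\ref{lem_levels}(1), $T^{-c_{l(i)}} \partial_{\theta_i} W$ has coefficients in $\Lambda_0$ and reduces to $\partial_{\theta_i} W_{l(i)}$. The Jacobian of this reduced system is block triangular with positive definite diagonal blocks. By Hensel's lemma, $\bar{x}$ lifts to a solution.
\end{proof}

\subsection{Thresholds of nearby tori}

For small $\xi \in M_\R = H^1(L;\R)$, let $L_\xi$ be a Lagrangian torus $C^1$-close to $L$ with area class $\omega_\lambda(\beta) + \la \xi, \beta \ra$. It is the graph of a closed one-form in a Weinstein neighborhood, and it is unique up to a small Hamiltonian isotopy. So the germ at the origin of $\xi \mapsto \e(L_\xi)$ is an invariant of the oriented spin Lagrangian $L$.

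\begin{proposition}\label{prop_germ}
For all sufficiently small $\xi \in M_{l,\R} \setminus M_{l-1,\R}$, we have
\[
\e(L_\xi) = c_l + \min_{v \in \Delta^\vee_l} \la \xi, v \ra.
\]
\end{proposition}

\begin{proof}
Let $\eta$ be the cutoff function used in Lemma~\ref{lem_torus}, and put
\[
\omega' \coloneqq \omega_\lambda + dd^c(\eta \log |z^\xi|).
\]
For small $\xi$ this is a K\"ahler form that agrees with $\omega_\lambda$ near $L$, and $\omega'(\beta) = \omega_\lambda(\beta) + \la \xi, \beta \ra$. Moser's argument identifies $(X, \omega', L)$ with $(X, \omega_\lambda, L_\xi)$. Thus we may compute with the holomorphic disks of $L$, changing only their areas.

Write $c \coloneqq c_l - \delta$ for the claimed value. Then $\delta > 0$ by Lemma~\ref{lem_levels}(3). Let $\beta \in C^\vee \cap \tN$ satisfy $\la \xi, \beta \ra \neq 0$. Its level is at most $l$. Since $\omega_\lambda$ is positive on $C^\vee \setminus \{0\}$, we have $|\la \xi, \beta \ra| \leq A \|\xi\| \, \omega_\lambda(\beta)$ for a uniform constant $A$. So for small $\xi$, Lemma~\ref{lem_levels}(1) gives
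\begin{equation}\label{eq_bounds}
\omega_\lambda(\beta) > c \quad \text{and} \quad \omega'(\beta) \geq c.
\end{equation}
Equality holds in the second inequality exactly when $\beta$ is tight of level $l$ and $\la \xi, \beta \ra = - \delta$.

For the upper bound, let $(\rho, b)$ be arbitrary, and apply \eqref{eq_m1} with $\theta = \xi$ and the form $\omega'$. The terms with $k \geq 1$ contain $b \equiv 0$ modulo $\Lambda_+$. Hence $\m_1^b(\xi) = T^c x$ with
\[
x \equiv - \delta \sum n_\beta \, \rho(\partial \beta) \cdot \one \mod \Lambda_+,
\]
summed over the classes for which equality holds. This sum is positive by Proposition~\ref{prop_pos} and Lemma~\ref{lem_levels}(2). Lemma~\ref{lem_algebra}(2) gives $\e(L_\xi) \leq c$.

For the lower bound, let $W'$ be the potential for $\omega'$. Only classes with $\la \xi, \beta \ra \neq 0$ contribute to $W' - W$. By \eqref{eq_bounds}, all derivatives of $W'$ at the point $x^*$ of Lemma~\ref{lem_crit} are divisible by $T^c$. By \eqref{eq_dW} and Lemma~\ref{lem_algebra}(1), so is the differential associated with $x^*$. Hence $\e(L_\xi) \geq c$.
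\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm_criterion}]
(1) At $x^*$ the differential vanishes on $H^1(L;\R)$ by \eqref{eq_dW}. It vanishes identically by Lemma~\ref{lem_algebra}(1), and (F4) applies.

(2) The symplectomorphism induces an isomorphism $M \cong M'$ matching the germs of the thresholds. By Proposition~\ref{prop_germ}, the set $M_{l,\R} \setminus M_{l-1,\R}$ consists of those nonzero $\xi$ for which $\e(L_{s\xi}) \to c_l$ as $s \to 0^+$. Since the numbers $c_l$ are distinct, $M_l$ corresponds to $M'_l$. The same proposition then shows that the support functions of the two polytopes agree.
\end{proof}

\section{Lusztig cones for flag manifolds}

In the remaining sections, we apply Theorem~\ref{thm_criterion} to prove the following.

\begin{theorem}[Theorem~\ref{thmD}]\label{thm_main}
Let $X = G/P$ and let $\lambda$ be a K\"ahler class. Assume that $(X, \omega_\lambda)$ is not a product of projective lines of pairwise distinct areas. Then there are Lagrangian tori $L_1, L_2, \dots$ in $(X, \omega_\lambda)$ with the following properties.
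\begin{enumerate}
\item Each $L_i$ is non-displaceable and meets every transverse Hamiltonian image of itself in at least $2^n$ points.
\item There are isomorphisms $\pi_2(X, L_i) \cong \pi_2(X, L_j)$ that preserve area and Maslov index and restrict to the identity on $\pi_2(X)$. If $\omega_\lambda$ is monotone, then each $L_i$ is monotone.
\item The tori $L_i$ are pairwise inequivalent.
\end{enumerate}
\end{theorem}

This section provides one adapted cone with some extra symmetry. Section~\ref{sec_mutation} mutates it and completes the proof.

\begin{definition}\label{def_pair}
A \emph{Demazure pair} for an adapted cone $C$ is a pair $w_1, w_2 \in M_1$ for which there are three distinct facet normals $\beta_1, \beta_2, \beta_3$ of $C$ such that
\begin{enumerate}
\item $\la w_1, \beta_1 \ra = 1$, $\la w_1, \beta_2 \ra = -1$, and $\la w_1, \beta \ra = 0$ for all other facet normals $\beta$;
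\item $\la w_2, \beta_1 \ra = 0$, $\la w_2, \beta_3 \ra = -1$, and $\la w_2, \beta \ra \geq 0$ for all other facet normals $\beta$.
\end{enumerate}
\end{definition}

\begin{example}\label{ex_quadric}
For $\CP^1 \times \CP^1$ with equal areas, there is a tower with $h = 1$. The Cox ring is $\C[y_1, y_2, y_3, y_4]$ with $\deg y_1 = \deg y_2$ and $\deg y_3 = \deg y_4$. The exponents of $y_1/y_2$ and $y_4/y_3$ form a Demazure pair for the trivial degeneration.
\end{example}

\begin{proposition}\label{prop_lusztig}
Every tower admits an adapted toric degeneration. If $G$ is simple and $G \neq \mathrm{SL}_2$, then its cone can be chosen to have a Demazure pair.
\end{proposition}

We first recall Lusztig's parametrization. Put $n_l \coloneqq \dim_\C X_l$. The sets of positive roots outside the Levi factors of $P_1, \dots, P_h$ are nested inversion sets. So there is a reduced expression of the longest element whose convex order $\gamma_1, \dots, \gamma_{n_+}$ on the positive roots lists the $n_l$ roots for $P_l$ first, for every $l$. Let $F_k$ be the root vector for $-\gamma_k$ in the corresponding PBW basis. The product
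\[
\exp(x_1 F_1) \cdots \exp(x_{n_+} F_{n_+})
\]
gives coordinates on the unipotent group $U^-$. Restriction to the big cell embeds each $H^0(G/B, \mathcal{L}_\nu)$ in $\C[U^-]$, compatibly with products. The monomials $x^m$ form the dual PBW basis. We use the following facts from \cite{Lus, Sai, Kas, BZ}; see also \cite{Kimura, FFL}.
\begin{itemize}
\item[(L1)] The dual canonical basis of $\C[U^-]$ is $\{ b_m \mid m \in \Z_{\geq 0}^{n_+} \}$, where $b_m$ has lexicographically largest term $x^m$.
\item[(L2)] The space $H^0(G/B, \mathcal{L}_\nu)$ is spanned by the $b_m$ with $\vep_i^*(m) \leq \nu_i$ for all $i$. Each $\vep_i^*$ extends to a continuous piecewise linear function on $\R_{\geq 0}^{n_+}$ whose pieces are integral linear forms.
\item[(L3)] If $\gamma_1$ is the simple root $\alpha_i$, then the crystal operator $\tilde{f}_i$ raises $m_1$ by one, and $\vep_i(m) = m_1$. Hence the $i$-strings in the crystal of highest weight $\nu$ are segments in the direction of the first coordinate, cut out by $m_1 \geq 0$ and
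\[
\phi(m, \nu) \coloneqq m_1 + \Bigl\la \nu - \sum_k m_k \gamma_k, \alpha_i^\vee \Bigr\ra \geq 0.
\]
\end{itemize}

\begin{proof}[Proof of Proposition~\ref{prop_lusztig}]
Leading exponents add under multiplication. So by (L1) and (L2), each $\vep_i^*$ is subadditive, and hence convex. For dominant $\nu \in \Pi_l$, the space $R_\nu$ lies in $\C[x_1, \dots, x_{n_l}]$, the coordinate ring of the big cell of $X_l$, and these spaces exhaust that ring. By Lemma~\ref{lem_degen}(1), we obtain a toric degeneration with $\tM_l = \Z^{n_l} \oplus \Pi_l$, $M_l = \Z^{n_l}$, and
\[
C_l = \bigl\{ (m, \nu) \in \R_{\geq 0}^{n_l} \times \Pi_{l,\R} \bigm| \nu_i \geq \vep_i^*(m) \text{ for all } i \in I_{P_l} \bigr\}.
\]
The facet normals of $C_l$ are the coordinates $m_k$ with $k \leq n_l$ and the forms $\nu_i - \ell(m)$, where $\ell$ is an integral linear form agreeing with $\vep_i^*$ on an open subset of $\R_{\geq 0}^{n_l}$. All of these are primitive. On $\R_{\geq 0}^{n_{l+1}}$, the convex function $\vep_i^*$ is the maximum of its linear pieces, so each such $\ell$ is the restriction of one of these pieces. Thus $C$ is adapted.

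Now let $G$ be simple and different from $\mathrm{SL}_2$. The highest root involves every simple root, so it equals $\gamma_k$ for some $k \leq n_1$. It is not simple, so $k \neq 1$. Let $e_1, e_k \in M_1$ be the coordinate vectors, and set
\[
w_1 \coloneqq e_1, \quad w_2 \coloneqq - e_k, \qquad \beta_1 \coloneqq m_1, \quad \beta_2 \coloneqq \phi, \quad \beta_3 \coloneqq m_k.
\]
By (L3), $C$ is cut out by $\beta_1 \geq 0$, $\beta_2 \geq 0$, and inequalities that are invariant under translation by $w_1$. We have $\la w_1, \beta_1 \ra = 1$ and $\la w_1, \beta_2 \ra = -1$. Since $\pm w_1 \notin C$, both $\beta_1$ and $\beta_2$ are facet normals. This proves condition (1) of Definition~\ref{def_pair}.

The vector $F_k$ is central in the Lie algebra of $U^-$, so it acts on $\C[U^-]$ as $\pm \partial/\partial x_k$. This operator preserves each $R_\nu$. If an element has leading exponent $m$ with $m_k > 0$, then its derivative has leading exponent $m - e_k$. So $p + w_2 \in C$ for every lattice point $p \in C$ with $\la p, \beta_3 \ra > 0$. Taking $p$ in the relative interior of a facet with normal $\beta \neq \beta_3$, we get $\la w_2, \beta \ra \geq 0$. This proves condition (2).
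\end{proof}

\section{Infinitely many adapted cones via cluster mutations}\label{sec_mutation}

The aim of this section is to make the polytope $\Delta^\vee_1$ arbitrarily long. The \emph{lattice diameter} $\diam \Delta$ of a polytope $\Delta$ is the largest $s$ such that $\Delta$ contains two points differing by $s$ times a nonzero lattice vector. It is invariant under lattice isomorphisms.

\begin{proposition}[Proposition~\ref{propC}]\label{prop_mutation}
Suppose that an adapted cone $C$ has a Demazure pair. Then there are adapted toric degenerations with cones $C^1, C^2, \dots$ such that $\diam \Delta^\vee_1(C^i) \to \infty$. Moreover, there are degree-preserving isomorphisms from the lattice of $C$ to that of $C^i$ which match the points $u_1, \dots, u_h$.
\end{proposition}

Let us first deduce the main theorem.

\begin{proof}[Proof of Theorem~\ref{thm_main}]
By hypothesis, $X = X' \times X''$, where $X'$ is either a flag manifold of a simple group other than $\mathrm{SL}_2$, or $\CP^1 \times \CP^1$ with equal areas. Choose towers for the two factors. By Proposition~\ref{prop_lusztig} and Example~\ref{ex_quadric}, Proposition~\ref{prop_mutation} gives adapted cones $C^1, C^2, \dots$ for $X'$. Fix an adapted cone $C''$ for $X''$.

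List the union of the numbers $c'_j$ and $c''_j$ as $c_1 > \dots > c_h$, and put $c_{h+1} = 0$. Let $l'$ and $l''$ count the $c'_j$ and the $c''_j$ that are at least $c_l$. The products $X_l = X'_{l'} \times X''_{l''}$, with $a_l = c_l - c_{l+1}$, form a tower for $\lambda$, where a factor with index zero is a point. Each $C^i \times C''$ is the cone of a toric degeneration adapted to this tower. If $c_l = c'_1$, then $\Delta^\vee_l(C^i \times C'')$ contains $\Delta^\vee_1(C^i) \times \{0\}$. After passing to a subsequence, the lattice diameters of these polytopes $\Delta^\vee_l$ are pairwise distinct.

Let $L_i$ be the torus of $C^i \times C''$. Property (1) is Theorem~\ref{thm_criterion}(1). Property (2) follows from \eqref{eq_area} and the last assertion of Proposition~\ref{prop_mutation}; for a monotone form we take towers with $h = 1$. An $n$-torus has $2^{n+1}$ choices of orientation and spin structure. So by Theorem~\ref{thm_criterion}(2), each equivalence class contains at most $2^{n+1}$ of the $L_i$. A further subsequence satisfies (3).
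\end{proof}

\subsection{A cluster algebra of rank two}

Let $(w_1, w_2)$ be a Demazure pair for $C$. Introduce variables $y_1, y_2, y_3$ for the facet normals $\beta_1, \beta_2, \beta_3$, and variables $x_1, \dots, x_e$ for the remaining ones. Let
\[
S \coloneqq \C[y_1, y_2, y_3, x_1, \dots, x_e].
\]
Pairing with the facet normals embeds $\tM$ in the exponent lattice $\Z^{e+3}$, and $C$ is the part of $\tM_\R$ in the positive orthant. We grade $S$ by $Q \coloneqq \Z^{e+3}/M_1$. Then $\C[C \cap \tM]$ is the part of $S$ with degrees in $\tM/M_1$. By Definition~\ref{def_pair},
\[
\chi^{w_1} = y_1/y_2, \qquad \chi^{w_2} = q \, y_2^{r-2}/y_3
\]
for an integer $r \geq 2$ and a monomial $q$ in $x_1, \dots, x_e$. If $q = 1$, then $r \geq 3$, because $-w_2 \notin C$.

\begin{lemma}\label{lem_u}
For every $l$, the monomial $\chi^{u_l}$ is $y_1 y_2 y_3$ times a monomial in $x_1, \dots, x_e$.
\end{lemma}

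\begin{proof}
Each of $-w_1, w_1, w_2$ is a nonzero element of $M_l$, so it is negative on some facet normal of $C_l$. As $C$ is adapted, this normal is the restriction of a facet normal of $C$, which can only be $\beta_1, \beta_2, \beta_3$, respectively. Hence $\la u_l, \beta_i \ra = 1$ for $i = 1,2,3$.
\end{proof}

Consider the element
\[
x_0 \coloneqq y_1 y_2 y_3 - q(y_1^r + y_2^r) \in S.
\]
It is $Q$-homogeneous, since its terms have ratios $\chi^{w_2 + (r-1)w_1}$ and $\chi^{w_2 - w_1}$. Let $\seed_0$ be the seed with unfrozen variables $y_1, y_2$, frozen variables $x_0, \dots, x_e$, and exchange matrix $\vep$ whose two rows are the exponents of
\[
\widehat{y}_1 \coloneqq q \, y_2^r / x_0, \qquad \widehat{y}_2 \coloneqq x_0 / (q \, y_1^r).
\]
Its principal part is $\left(\begin{smallmatrix} 0 & r \\ -r & 0 \end{smallmatrix}\right)$. Let $\mathcal{A}$ be the cluster algebra of $\seed_0$, with the frozen variables inverted. The two adjacent cluster variables are
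\begin{equation}\label{eq_adjacent}
y_1' = \frac{x_0 + q y_2^r}{y_1} = y_2 y_3 - q y_1^{r-1}, \qquad y_2' = \frac{x_0 + q y_1^r}{y_2} = y_1 y_3 - q y_2^{r-1}.
\end{equation}
In each seed $\seed$, the rows of the exchange matrix define monomials $\widehat{y}_1, \widehat{y}_2$ of $Q$-degree zero, and all cluster variables are $Q$-homogeneous. An element is \emph{pointed} in $\seed$ if it is a Laurent monomial in the variables of $\seed$ times a polynomial in $\widehat{y}_1, \widehat{y}_2$ with constant term $1$. The exponent of this monomial is its \emph{$g$-vector}. We use the following facts about this acyclic seed of full rank.
\begin{itemize}
\item[(C1)] The algebra $\mathcal{A}$ is generated by $y_1, y_2, y_1', y_2'$, and the $x_j^{\pm 1}$ \cite{BFZ}.
\item[(C2)] It has a basis of theta functions containing the cluster monomials. Their structure constants, and their Laurent coefficients in each seed, are non-negative \cite[Theorem 0.3 and Proposition 0.14]{GHKK}.
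\item[(C3)] In each seed, the theta functions are pointed and have distinct $g$-vectors. Under mutation in the direction $k$, the $g$-vector changes by the tropicalized mutation
\[
\mu_k^T \colon \quad g_k \mapsto - g_k, \qquad g_j \mapsto g_j + [\vep_{kj}]_+ [g_k]_+ - [-\vep_{kj}]_+ [-g_k]_+ \quad (j \neq k),
\]
where $[c]_+ = \max(c,0)$; see \cite{GHKK} and \cite[Section 4]{FO}.
\item[(C4)] The element
\[
y_3 = \frac{x_0 + q y_1^r + q y_2^r}{y_1 y_2} = \frac{q y_1^{r-1}}{y_2} \bigl( 1 + \widehat{y}_2 + \widehat{y}_1 \widehat{y}_2 \bigr)
\]
is a theta function.
\end{itemize}
To see (C4), set the frozen variables equal to $1$. Then $y_3$ becomes the greedy element $x[1,1]$ of \cite{LLZ}, which is a theta function by \cite{CGM}. The polynomial in $\widehat{y}_1, \widehat{y}_2$ attached to a theta function is unaffected by this specialization, because the principal part of $\vep$ is invertible over $\mathbb{Q}$.

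\begin{lemma}\label{lem_theta}
The theta functions contained in $S$ form a basis of $S$. In every seed, the frozen components of their $g$-vectors are non-negative.
\end{lemma}

\begin{proof}
For $0 \leq j \leq e$, let $\ord_j$ be the lowest exponent of $x_j$ in the Laurent expansion in a seed. It does not depend on the seed, since no exchange binomial is divisible by $x_j$. We claim that
\begin{equation}\label{eq_S}
S = \{ f \in \mathcal{A} \mid \ord_j f \geq 0 \text{ for all } j \}.
\end{equation}
By (C4), $S \subset \mathcal{A}$. By (C1) and \eqref{eq_adjacent}, $\mathcal{A} \subset S[(x_0 \cdots x_e)^{-1}]$. Moreover,
\[
S[(y_1 y_2)^{-1}] = \C[y_1^{\pm 1}, y_2^{\pm 1}, x_0, \dots, x_e].
\]
Since $x_0 \cdots x_e$ and $y_1 y_2$ are coprime in the polynomial ring $S$, the intersection of these two localizations is $S$. This proves \eqref{eq_S}.

By (C2) and (C4), a monomial in $y_1, y_2, y_3, x_1, \dots, x_e$ is a positive combination of theta functions. Their Laurent expansions have non-negative coefficients, so no cancellation occurs. Hence each of them has $\ord_j \geq 0$ for all $j$ and lies in $S$. The second assertion follows from \eqref{eq_S}.
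\end{proof}

\subsection{Mutations of the cone}

For a seed $\seed$, let $\Gamma_\seed$ be the set of $g$-vectors of the basis in Lemma~\ref{lem_theta}. Choose a monomial order in which $\widehat{y}_1, \widehat{y}_2 < 1$. By (C3), $\Gamma_\seed$ is the semigroup of leading exponents of $S$, and $\Gamma_{\mu_k(\seed)} = \mu_k^T(\Gamma_\seed)$.

Let us compute $\Gamma_{\seed_0}$. The leading monomials of $y_3$ and $y_1'$ are $q y_1^{r-1}/y_2$ and $x_0/y_1$. By \eqref{eq_adjacent}, $S$ is spanned by the monomials in $y_1, y_2, y_3, y_1', x_1, \dots, x_e$ that do not contain both $y_2$ and $y_3$. Define a map $\tau_0$ on $\Z^{e+3}$ by sending the exponent of $y_1^{i_1} y_2^{i_2} y_3^{i_3} \mathbf{x}$, where $\mathbf{x}$ is a Laurent monomial in $x_1, \dots, x_e$, to the exponent of
\[
y_1^{i_1} \, y_2^{i_2 - k} \, \bigl( q y_1^{r-1}/y_2 \bigr)^{i_3 - k} \, (x_0/y_1)^k \, \mathbf{x}, \qquad k = \min(i_2, i_3).
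\]
The $y_2$-exponent of the image is $i_2 - i_3$. On each of the half-spaces $i_2 \geq i_3$ and $i_2 \leq i_3$, the map $\tau_0$ is given by a lattice isomorphism. So $\tau_0$ is a bijection, the spanning monomials above have distinct leading terms, and
\[
\Gamma_{\seed_0} = \tau_0 (\Z_{\geq 0}^{e+3}).
\]

For a seed $\seed$, let $\tau_\seed$ be the composition of $\tau_0$ with the maps $\mu_k^T$ along a path from $\seed_0$ to $\seed$. Every factor of $\tau_\seed$ preserves the $Q$-degree. It consists of two lattice isomorphisms glued along a hyperplane, and in its target this hyperplane is $\{ g_k = 0 \}$ for an unfrozen index $k$. Let $\tM_l^\seed$ be the lattice of exponents in the seed $\seed$ with $Q$-degree in $\tM_l/M_1$. Put
\[
\tM^\seed \coloneqq \tM^\seed_h = \tau_\seed(\tM), \qquad C^\seed \coloneqq \tau_\seed(C).
\]

\begin{lemma}\label{lem_adapted}
The set $C^\seed$ is the cone of an adapted toric degeneration. Its distinguished points are $\tau_\seed(u_1), \dots, \tau_\seed(u_h)$. They are exponents of monomials in the frozen variables, and these monomials do not depend on $\seed$.
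\end{lemma}

\begin{proof}
The set $C^\seed$ is a finite union of rational polyhedral cones, and its lattice points form the semigroup $\Gamma_\seed \cap \tM^\seed$. So it is convex, and hence a rational polyhedral cone. By Lemma~\ref{lem_degen}(1), $\C[C \cap \tM]$ degenerates to $\C[C^\seed \cap \tM^\seed]$. By Lemma~\ref{lem_degen}(2), so does $R$.

The homeomorphism $\tau_\seed$ preserves degrees, so $C_l^\seed = \tau_\seed(C_l)$, and this face spans $\tM^\seed_{l,\R}$. The point $\tau_\seed(u_l)$ is a lattice point of degree $\kappa_l$ in its relative interior. It is therefore the distinguished point, by Lemma~\ref{lem_torus}(2). The map $\tau_0$ sends the exponent of $y_1 y_2 y_3 \mathbf{x}$ to that of $x_0 \mathbf{x}$, and each $\mu_k^T$ fixes frozen monomials. So the last assertion follows from Lemma~\ref{lem_u}.

We prove that $C^\seed$ is adapted by induction on the number of factors of $\tau_\seed$. Let $\tau$ be the last factor, with hyperplane $\{ g_k = 0 \}$. This hyperplane contains the relative interior point $\tau_\seed(u_l)$ of $C_l^\seed$. It does not contain $\tM_l^\seed$, because the other row of the exchange matrix lies in $\tM_l^\seed$ and has $k^{\mathrm{th}}$ entry $\pm r$. Hence it contains no facet of $C_l^\seed$.

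Given a facet of $C_l^\seed$, choose a point $p$ in its relative interior with $g_k(p) \neq 0$. Near $p$, the map $\tau^{-1}$ is a lattice isomorphism preserving the $Q$-degree. It identifies the germs of $C_l^\seed \subset C_{l+1}^\seed$ at $p$, and their lattices, with those of the preceding cone at $\tau^{-1}(p)$. By induction, the facet normal lifts for the preceding cone. The lift vanishes at $\tau^{-1}(p)$, so it corresponds to a facet normal of $C_{l+1}^\seed$, which is the required lift.
\end{proof}

\subsection{Exchange matrices with a large entry}

We now follow the argument of \cite[Section 4]{CKKP1} to produce a long segment.

\begin{proof}[Proof of Proposition~\ref{prop_mutation}]
If $q \neq 1$, let $j$ be the index of a variable dividing $q$, with exponent $b > 0$. If $q = 1$, let $j$ be the index of $x_0$. Mutate at the second index and then interchange the two unfrozen indices. This restores the principal part of $\vep$ and changes its $j^{\mathrm{th}}$ column by
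\[
(\vep_{1j}, \vep_{2j}) \longmapsto \bigl( - \vep_{2j}, \ \vep_{1j} + r [\vep_{2j}]_+ \bigr).
\]
In the first case, $(b, -b) \mapsto (b, b) \mapsto (-b, (r+1) b)$. In the second case, $r \geq 3$ and $(-1, 1) \mapsto (-1, r-1)$. In both cases we reach a column $(-c, c')$ with $0 < c < c'$. Such a column is sent to $(-c', rc' - c)$, and $rc' - c > c'$. Iterating, we obtain seeds $\seed$ in which $\vep_{1j} \to - \infty$.

Fix such a seed with $\vep_{1j} < 0$. By Lemma~\ref{lem_theta}, the coordinate $g_j$ is non-negative on $C^\seed$ and on $\mu_1^T(C^\seed)$. By (C3), the second fact says that $g_j + |\vep_{1j}| g_1 \geq 0$ on the part of $C^\seed$ where $g_1 \leq 0$. Where $g_1 \geq 0$, this inequality follows from the first fact. Thus both
\[
g_j \quad \text{and} \quad g_j + |\vep_{1j}| \, g_1
\]
are non-negative on $C_1^\seed$.

By Lemma~\ref{lem_adapted}, the two functionals take the same value $v$ at $\tau_\seed(u_1)$, and $v$ does not depend on $\seed$. The two rows of $\vep$ have $Q$-degree zero, so they lie in the degree zero part $M_1^\seed$ of $\tM_1^\seed$. The first row shows that $g_j$ is nonzero on $\tM_1^\seed$, whence $v > 0$. The second row shows that $g_1$ is nonzero on $M_1^\seed$. After division by $v$, the two functionals restrict to points of $\Delta^\vee_1(C^\seed)$. Therefore
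\[
\diam \Delta^\vee_1(C^\seed) \geq |\vep_{1j}|/v \longrightarrow \infty.
\]

Finally, choose one of the two linear pieces of each factor of $\tau_\seed$ and compose them. We obtain a degree-preserving isomorphism $\tM \to \tM^\seed$. It sends $u_l$ to $\tau_\seed(u_l)$, since at each step this point lies on the hyperplane where the two pieces agree.
\end{proof}

\begin{thebibliography}{99}

\bibitem{And} D. Anderson, \emph{Okounkov bodies and toric degenerations}, Math. Ann. \textbf{356} (2013).

\bibitem{Aur} D. Auroux, \emph{Infinitely many monotone Lagrangian tori in $\R^6$}, Invent. Math. \textbf{201} (2015).

\bibitem{BFZ} A. Berenstein, S. Fomin, and A. Zelevinsky, \emph{Cluster algebras III: upper bounds and double Bruhat cells}, Duke Math. J. \textbf{126} (2005).

\bibitem{BZ} A. Berenstein and A. Zelevinsky, \emph{Tensor product multiplicities, canonical bases and totally positive varieties}, Invent. Math. \textbf{143} (2001).

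\bibitem{Bre} J. Brendel, \emph{Local exotic tori}, Trans. Amer. Math. Soc. \textbf{378} (2025).

\bibitem{BHS} J. Brendel, J. Hauber, and J. Schmitz, \emph{Semi-local exotic Lagrangian tori in dimension four}, arXiv:2403.00408.

\bibitem{Cal} P. Caldero, \emph{Toric degenerations of Schubert varieties}, Transform. Groups \textbf{7} (2002).

\bibitem{CHW} S. Chanda, A. Hirschi, and L. Wang, \emph{Infinitely many monotone Lagrangian tori in higher projective spaces}, arXiv:2307.06934.

\bibitem{Che} Yu. Chekanov, \emph{Lagrangian tori in a symplectic vector space and global symplectomorphisms}, Math. Z. \textbf{223} (1996).

\bibitem{CGM} M.-W. Cheung, M. Gross, G. Muller, G. Musiker, D. Rupel, S. Stella, and H. Williams, \emph{The greedy basis equals the theta basis: a rank two haiku}, J. Combin. Theory Ser. A \textbf{145} (2017).

\bibitem{CO} C.-H. Cho and Y.-G. Oh, \emph{Floer cohomology and disc instantons of Lagrangian torus fibers in Fano toric manifolds}, Asian J. Math. \textbf{10} (2006).

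\bibitem{CKKP1} Y. Cho, M. Kim, Y. Kim, and E. Park, \emph{Cluster algebras and monotone Lagrangian tori}, arXiv:2401.00252.

\bibitem{CKKP2} Y. Cho, M. Kim, Y. Kim, and E. Park, \emph{Newton--Okounkov bodies of partial flag varieties via cluster algebras}, arXiv:2606.08570.

\bibitem{CKO} Y. Cho, Y. Kim, and Y.-G. Oh, \emph{A critical point analysis of Landau--Ginzburg potentials with bulk in Gelfand--Cetlin systems}, arXiv:1911.04302.

\bibitem{DTVW} L. Diogo, D. Tonkonog, R. Vianna, and W. Wu, \emph{An open-string quantum Lefschetz formula: monotone case}, arXiv:2612.15246.

\bibitem{FFL} X. Fang, G. Fourier, and P. Littelmann, \emph{Essential bases and toric degenerations arising from birational sequences}, Adv. Math. \textbf{312} (2017).

\bibitem{FZ} S. Fomin and A. Zelevinsky, \emph{Cluster algebras I: foundations}, J. Amer. Math. Soc. \textbf{15} (2002).

\bibitem{FO} N. Fujita and H. Oya, \emph{Newton--Okounkov polytopes of Schubert varieties arising from cluster structures}, arXiv:2002.09912.

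\bibitem{Fuk} K. Fukaya, \emph{Cyclic symmetry and adic convergence in Lagrangian Floer theory}, Kyoto J. Math. \textbf{50} (2010).

\bibitem{FOOO} K. Fukaya, Y.-G. Oh, H. Ohta, and K. Ono, \emph{Lagrangian intersection Floer theory: anomaly and obstruction}, AMS/IP Stud. Adv. Math. \textbf{46}, 2009.

\bibitem{FOOO1} K. Fukaya, Y.-G. Oh, H. Ohta, and K. Ono, \emph{Lagrangian Floer theory on compact toric manifolds I}, Duke Math. J. \textbf{151} (2010).

\bibitem{FOOO2} K. Fukaya, Y.-G. Oh, H. Ohta, and K. Ono, \emph{Lagrangian Floer theory on compact toric manifolds II: bulk deformations}, Selecta Math. \textbf{17} (2011).

\bibitem{GHKK} M. Gross, P. Hacking, S. Keel, and M. Kontsevich, \emph{Canonical bases for cluster algebras}, J. Amer. Math. Soc. \textbf{31} (2018).

\bibitem{HS} M. Haiman and B. Sturmfels, \emph{Multigraded Hilbert schemes}, J. Algebraic Geom. \textbf{13} (2004).

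\bibitem{HK} M. Harada and K. Kaveh, \emph{Integrable systems, toric degenerations and Okounkov bodies}, Invent. Math. \textbf{202} (2015).

\bibitem{JR} J. Judd and K. Rietsch, \emph{The tropical critical point and mirror symmetry}, arXiv:1911.04463.

\bibitem{Kas} M. Kashiwara, \emph{The crystal base and Littelmann's refined Demazure character formula}, Duke Math. J. \textbf{71} (1993).

\bibitem{KY} S. Keel and T. Y. Yu, \emph{The Frobenius structure theorem for affine log Calabi--Yau varieties containing a torus}, Ann. of Math. \textbf{198} (2023).

\bibitem{Kim} Y. Kim, \emph{Lifting holomorphic disks from flag varieties to basic affine spaces}, arXiv:2608.15571.

\bibitem{Kimura} Y. Kimura, \emph{Quantum unipotent subgroup and dual canonical basis}, Kyoto J. Math. \textbf{52} (2012).

\bibitem{LLZ} K. Lee, L. Li, and A. Zelevinsky, \emph{Greedy elements in rank 2 cluster algebras}, Selecta Math. \textbf{20} (2014).

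\bibitem{Lus} G. Lusztig, \emph{Introduction to quantum groups}, Progr. Math. \textbf{110}, Birkh\"auser, 1993.

\bibitem{NNU} T. Nishinou, Y. Nohara, and K. Ueda, \emph{Toric degenerations of Gelfand--Cetlin systems and potential functions}, Adv. Math. \textbf{224} (2010).

\bibitem{Pab} M. Pabiniak, \emph{Displacing (Lagrangian) submanifolds in the manifolds of full flags}, Adv. Geom. \textbf{15} (2015).

\bibitem{Sai} Y. Saito, \emph{PBW basis of quantized universal enveloping algebras}, Publ. Res. Inst. Math. Sci. \textbf{30} (1994).

\bibitem{Via1} R. Vianna, \emph{Infinitely many exotic monotone Lagrangian tori in $\mathbb{CP}^2$}, J. Topol. \textbf{9} (2016).

\bibitem{Via2} R. Vianna, \emph{Infinitely many monotone Lagrangian tori in del Pezzo surfaces}, Selecta Math. \textbf{23} (2017).

\end{thebibliography}

\end{document}
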